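\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumptions}{Assumptions}

\newcommand{\F}{\mathfrak{F}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\BB}{\mathscr{B}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\An}{\mathscr{A}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\SD}{\mathsf{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Zg}{\mathfrak{Z}}
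\newcommand{\Rep}{\mathsf{Rep}_k^\infty}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cind}{c-ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Recovering a $p$-adic group from its smooth mod-$p$ representations and from its Hecke differential graded algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The pro-$p$ Iwahori--Hecke algebra of a split reductive group $G$ over a $p$-adic field $\F$ depends on $\F$ only through its residue field. Schneider refined it to a differential graded algebra, whose cohomology is the pro-$p$ Iwahori--Hecke $\Ext$-algebra.

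We show that this refinement remembers the field. More precisely, if $G$ has an irreducible root system and no element of order $p$, then the abstract abelian category of smooth mod-$p$ representations of $G$ determines both $\F$ and the root system, and so does the differential graded algebra. The proof has two main parts. First, equivalences between such categories lift to characteristic zero. Second, the centre of the enveloping algebra acts on every $p$-adic deformation of a compact object, with no analyticity assumption.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Fix a finite extension $\F$ of $\Qp$, a split connected reductive group $\GG$ over $\F$, and a field $k$ of characteristic $p$. We are interested in the category $\Rep(G)$ of smooth $k$-linear representations of $G=\GG(\F)$.

The first approximation to this category is the Hecke algebra $H$ of a pro-$p$ Iwahori subgroup $I$. By its presentation \cite{Vig}, $H$ depends only on the root datum and on the residue field of $\F$. Schneider \cite{Sch} replaced $H$ with the differential graded algebra
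\[
\mathcal H^\bullet=R\End_G(k[G/I])^{\mathrm{op}}
\]
and proved that, for torsion-free $I$, its derived category is the derived category $D(G)$ of $\Rep(G)$. The cohomology algebra $E^\ast$ of $\mathcal H^\bullet$ was studied by Ollivier--Schneider \cite{OSext,OSsl2}. Bodon \cite{Bod} proved that $E^\ast$ is finitely generated in semisimple rank one over unramified fields, and gave a presentation for $\SL_2(\Qp)$, in both cases for $p\geq5$. No explicit description of $\mathcal H^\bullet$ is available in general.

Behind this programme lies a basic question, in the spirit of those raised by Harris \cite{Har}: how much arithmetic do $\mathcal H^\bullet$ and $\Rep(G)$ contain? In particular, do they determine $\F$? Several neighbouring objects do not.
\begin{itemize}
\item The algebra $H$ does not, as we have just recalled.
\item The category $\Rep(\F^\times)$ does not, because $\F^\times\cong\mathbb Z\times\mu(\F)\times\Zp^{[\F:\Qp]}$.
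\item The category of smooth \emph{complex} representations of $\GL_2(\F)$ is independent of $\F$, by a theorem of Karemaker \cite{Kar}.
\item The absolute Galois group of $\F$ does not determine $\F$. Mochizuki \cite{Moc} showed that it does once the ramification filtration is added.
\end{itemize}
The last point is relevant because $\Rep(\GL_n(\F))$ is expected to be described by sheaves on a moduli stack of Galois representations \cite{EGH}.

\subsection{Main results}

We answer the question in the affirmative. Consider a second group $G'=\GG'(\F')$ of the same kind.

\begin{thm*}[Theorem \ref{thmMain}]
Assume that $\GG$ and $\GG'$ have irreducible root systems and that $G$ and $G'$ have no element of order $p$. If $\Rep(G)$ and $\Rep(G')$ are equivalent as $k$-linear categories, then $\F\cong\F'$ over $\Qp$ and the two root systems are isomorphic.
\end{thm*}

The equivalence is arbitrary: it need not respect underlying vector spaces, tensor products or $I$-invariants. It follows that $G\cong G'$ if the groups are both simply connected, both adjoint, or both general linear. For $\GL_n(\F)$ with $n\geq 2$ the hypothesis reads $n<[\F(\mu_p):\F]$. It holds when $p>en+1$, where $e$ is the ramification index of $\F$, and it also holds for many wildly ramified fields.

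\begin{cor*}[Corollary \ref{corDGA}]
Under the same assumptions on $G$ and $G'$, the same conclusion holds if their Hecke differential graded algebras are quasi-isomorphic.
\end{cor*}

For example, take $\GL_2$ over the two ramified quadratic extensions of $\Qp$, with $p\geq7$. The algebras $H$ are isomorphic and the categories of complex representations are equivalent, but the algebras $\mathcal H^\bullet$ are not quasi-isomorphic.

We now describe the proof. In \S\ref{secIntrinsic} we reduce to groups with trivial centre, and we characterize the trivial representation and one principal series in categorical terms. We also dispose of the group $\mathrm{PGL}_2(\Qp)$ and its subgroups of finite index. For the remaining groups we show in \S\ref{secLift} that the second Hochschild cohomology group of $\Rep(G)$ vanishes, with the following consequence.

\begin{prop*}[Proposition \ref{propLift}]
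After these reductions, an equivalence $\Phi\colon\Rep(G)\to\Rep(G')$ lifts to a fully faithful functor $\tPhi$ on $p$-adically complete torsion-free representations over the Witt vectors.
\end{prop*}

In characteristic zero one can speak of infinitesimal characters. However, $\tPhi$ comes from obstruction theory, and we have no control over its effect on locally analytic vectors. The following result, proved in \S\ref{secCasimir}, gets around this difficulty.

\begin{thm*}[Theorem \ref{thmCasimir}]
Let $V$ be a $p$-adically complete torsion-free representation whose reduction is a direct sum of copies of a compact object of $D(G)$. After a finite extension of scalars, each element of the centre of the enveloping algebra defines a central endomorphism of $V[1/p]$, compatible with all maps from $V$ to principal series.
\end{thm*}

In \S\ref{secInf} we deduce that $\tPhi$ preserves the relation of having the same infinitesimal character. In \S\ref{secMain} we show that it therefore induces a $\Qp$-linear isomorphism of Cartan subalgebras which respects the groups $\prod_{\F\hookrightarrow\overline{\mathbb Q}_p}W_0$, where $W_0$ is the Weyl group. The field $\F$ is the commutant of this group.

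We do not treat groups with elements of order $p$, nor equivalences of derived categories that fail to preserve the standard $t$-structures.

\subsection{Sources of the method}

Recovering a field from the weights of characters is parallel to the use of Hodge--Tate theory in \cite{Moc}. The vanishing in \S\ref{secLift} is a version in degree two of the computation of the Bernstein centre by Ardakov--Schneider \cite{AS}. The coefficient systems of \S\ref{secCasimir} are analytic variants of those of Schneider--Stuhler \cite{SSt}, and we contract them as in \cite{OSgor}. The estimates there are modelled on Tate--Sen theory and on Faltings' small representations. Infinitesimal characters in families of admissible representations were constructed by different means in \cite{DPS}. The argument of \S\ref{secInf} is close to Kohlhaase's description of invariant distributions \cite{Koh07}, and \S\ref{secMain} uses the integral logarithm of Oliver and Taylor \cite{Oli}.

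\section{Setting and background}

\subsection{Notation and assumptions}

Throughout, $\GG$ has an irreducible root system and $G$ has no element of order $p$. The same holds for $G'$, to which primed symbols refer. Equivalences are $k$-linear. A smooth representation over $\overline k$ is an object $V$ of $\Rep(G)$ with a $k$-algebra map $\overline k\to\End_G(V)$. Hence equivalences extend to $\overline k$, and \emph{we assume that $k$ is algebraically closed}.

Let $Z$ be the centre of $G$, and let $\Gsc$ be the group of points of the simply connected cover of the derived group. Let $\g$ be the Lie algebra of $G/Z$, regarded over $\Qp$. Dimensions are taken over $\Qp$ unless stated otherwise. We put $d=\dim\g$ and denote by $r$ the rank of the root system.

Our assumption has two consequences.
\begin{itemize}
\item The Weyl group $W_0$ is a quotient of a finite subgroup of $G$, so $p\nmid|W_0|$. Hence the maps $\Gsc\to G/Z\to\GG^{\mathrm{ad}}(\F)$ have finite kernels and cokernels of order prime to $p$, and none of these groups has an element of order $p$.
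\item The group $\SL_2(\F)$ has no element of order $p$, so $[\F(\mu_p):\F]\geq3$. Hence $p\geq5$, $\mu_p\not\subset\F$, and the mod-$p$ cyclotomic character $\omega$ of $\F^\times$ satisfies $\omega^2\neq1$.
\end{itemize}

The semisimple building $\BB$ is a contractible simplicial complex of dimension $r$. We fix a chamber $C$, and write $\Ch_\bullet(\BB,-)$ for oriented chains with values in a coefficient system. For $\Gsc$ and $G/Z$ the stabilizers of facets are compact of cohomological dimension $d$. The resolution $\Ch_\bullet(\BB,k)\otimes V\to V$ gives a spectral sequence
\begin{equation}\label{eqBuilding}
E_1^{a,b}=\bigoplus_{F}\Ext^b_{\operatorname{Stab}(F)}(V\otimes\mathrm{or}_F,V')\Longrightarrow\Ext^{a+b}(V,V'),
\end{equation}
where $F$ runs over the orbits of $a$-dimensional facets. In particular, $\Ext$-groups vanish above degree $d+r$, and the trivial representation is compact in the derived category.

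For every open pro-$p$ subgroup $K$, the representation $\XX_K=k[G/K]$ is a compact generator of $D(G)$ \cite{Sch}. So the compact objects form the thick subcategory generated by $\XX_K$. The same holds for $G/Z$.

\subsection{Cohomology of compact groups}

For a torsion-free analytic pro-$p$ group $K$, Poincar\'e duality \cite{Laz} reads
\begin{equation}\label{eqPD}
\Ext^i_K(V,k)\cong H^{\dim K-i}(K,V)^\ast,
\end{equation}
and restriction is dual to corestriction. This also holds for all compact open subgroups of $\Gsc$ and $G/Z$, compatibly with conjugation, because $\det\Ad=1$.

By a \emph{uniform subgroup} of $G/Z$ we mean a subgroup $K=\exp(\kk)$, where $\kk\subset\g$ is a finitely generated $\Zp$-module with $[\kk,\kk]\subset p\kk$ on which the exponential series of the adjoint representation converges. This class is stable under conjugation and finite intersections. Lazard's theorem gives $H^\ast(K,k)=\bigwedge^\ast\Hom(\kk,k)$. The cosets of $\exp(p^n\kk)$ in $K$ correspond to the additive cosets of $p^n\kk$ in $\kk$ \cite[Chapter 4]{DDMS}.

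\begin{lmm}\label{lmmOrbits}
Let a $p$-adic Lie group $\Gamma$ act continuously on a locally profinite space $Y$, with all orbits of dimension at least $m$. Then $\Ext^i_\Gamma(C_c^\infty(Y,k),k)=0$ for $i<m$.
\end{lmm}

\begin{proof}
Choose a torsion-free open pro-$p$ subgroup $U$. Tensoring with the resolution
\begin{equation}\label{eqBar}
\cdots\to k[(\Gamma/U)^2]\to k[\Gamma/U]\to k\to0
\end{equation}
reduces us to the case where $\Gamma$ is itself torsion-free and pro-$p$. Then $H^j(\Gamma,C_c^\infty(Y,k))$ is the space of compactly supported sections of a sheaf on $\Gamma\backslash Y$. Its stalk at the orbit of $y$ is $H^j(\Gamma_y,k)$, which vanishes for $j>\dim\Gamma-m$. Now apply \eqref{eqPD}.
\end{proof}

\subsection{Lattices}

Let $\Lambda$ be the ring of Witt vectors of $k$, let $\Lambda_n=\Lambda/p^n$, and let $\overline L$ be an algebraic closure of $\Lambda[1/p]$. The letter $L$ denotes a finite subextension, with ring of integers $\OO$, uniformizer $\varpi$ and ramification index $e_L$.

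Let $\TT_\OO$ be the category of smooth representations on torsion $\OO$-modules. An \emph{$\OO$-lattice} is a representation $V$ on a $p$-adically complete torsion-free $\OO$-module such that every $V/p^nV$ is smooth. The functor $V\mapsto V^\dagger=V\otimes_\OO L/\OO$ identifies lattices with the divisible objects of $\TT_\OO$.

\section{The trivial representation and one principal series are intrinsic}\label{secIntrinsic}

\subsection{The trivial representation}

For an irreducible admissible representation $\pi$ of $G$, let $\mathcal C_\pi\subset\Rep(G)$ be the category of representations with the same central character as $\pi$.

\begin{lmm}\label{lmmTrivial}
The injective dimension of $\pi$ in $\mathcal C_\pi$ is at most $d+r$. Equality holds if and only if $\pi$ is a character.
\end{lmm}

\begin{proof}
The map $Z\times\Gsc\to G$ has kernel and cokernel of order prime to $p$. So the $\Ext$-groups in $\mathcal C_\pi$ are direct summands of those over $\Gsc$, which gives the bound. Let $J\subset\Gsc$ be the stabilizer of $C$. By \eqref{eqBuilding},
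\[
\Ext^{d+r}_{\Gsc}(V,\pi)=\operatorname{coker}\Big(\bigoplus_P\Ext^d_P(V,\pi)\to\Ext^d_J(V,\pi)\Big),
\]
where $P$ runs over the stabilizers of the panels of $C$.

If this group is nonzero, then $H^d(J_1,\pi)\neq0$ for the pro-$p$ Sylow subgroup $J_1$ of $J$. By \eqref{eqPD} the linear dual $\pi^\ast$ has a nonzero smooth vector. The smooth vectors form a $G$-stable subspace, which is finite-dimensional because $\pi^\ast$ is a noetherian $k[[J_1]]$-module. So $\pi$ is finite-dimensional. Then $\Gsc$ acts trivially, and $\pi$ is a character.

For the converse we may twist and take $\pi=k$. The cokernel above is then dual to the kernel of the trace map $V^J\to\bigoplus_PV^P$. Let $V$ be the vector space on the set of chambers, modulo the sum of the chambers around each panel. The class of $C$ lies in this kernel. It is nonzero, because the alternating sum of the coefficients along an apartment containing $C$ is a linear form on $V$. Hence $\Ext^{d+r}_{\Gsc}(V,k)\neq0$. It remains to induce $V$ from the image of $\Gsc$ to $G/Z$.
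\end{proof}

\begin{prop}\label{propReduction}
Assume that $\Rep(G)$ and $\Rep(G')$ are equivalent. Then $d+r=d'+r'$, and there is an equivalence $\Rep(G/Z)\to\Rep(G'/Z')$ which preserves the trivial representation.
\end{prop}

\begin{proof}
The centre of the category $\Rep(G)$ is $\varprojlim k[Z/Z_0]$, the limit being over the compact open subgroups $Z_0\subset Z$ \cite{AS}. So $\mathcal C_\pi$ consists of the objects killed by the annihilator of $\pi$ in the centre. Admissibility is also categorical: it means that $\Hom(V,\pi)$ is finite-dimensional for every finitely generated $V$. By Lemma \ref{lmmTrivial}, we get $d+r=d'+r'$, and the image of $k$ is a character. Twist by its inverse and restrict to $\mathcal C_k=\Rep(G/Z)$.
\end{proof}

We have $d+r=4$ exactly when $\F=\Qp$ and the root system is $A_1$. So the main theorem is proved in this case.

\begin{assumptions}
From here until the end of \S\ref{subsecLinear} we replace $G$ by $G/Z$ and $G'$ by $G'/Z'$. We assume that $d+r>4$, and we fix an equivalence $\Phi\colon\Rep(G)\to\Rep(G')$ with $\Phi(k)\cong k$.
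\end{assumptions}

Thus $G$ is open of finite index in $\GG^{\mathrm{ad}}(\F)$. Let $B=TN$ be its intersection with a Borel subgroup, and let $T^1$ be the maximal pro-$p$ subgroup of $T$. Let $G_F$ be the pointwise stabilizer of a facet $F$. It has index prime to $p$ in $\operatorname{Stab}(F)$.

\subsection{A principal series}

We use the derived smooth dual $\SD(V)=R\underline{\Hom}(V,k)$, whose cohomology is $\SD^j(V)=\varinjlim_K\Ext^j_K(V,k)$. We need the following facts.
\begin{enumerate}[label=(D\arabic*)]
\item In $D(G)$ one has $\Hom(V,\SD V')=\Hom(V',\SD V)$. If $V$ is admissible, then $V\cong\SD\SD V$ \cite{SSo}.
\item If $V$ is admissible, then $\SD^j(V)=0$ for $j$ greater than the Gelfand--Kirillov dimension of $V$. For a parabolic subgroup $P$ one has $\SD(\Ind_P^Gk)=(\Ind_P^G\delta_P)[-\dim G/P]$ for a character $\delta_P$. The character $\delta=\delta_B$ satisfies $\delta\circ\check\alpha=\omega^{\pm2}$ for every simple root $\alpha$ \cite[\S\S3--5]{Koh17}.
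\item The cohomology with compact support of $\BB$ is the Steinberg representation $\St$, placed in degree $r$. It has a left resolution whose term in degree $a$ is $\bigoplus_P\Ind_P^Gk$, the sum being over the $P\supset B$ of semisimple rank $a$ \cite{BS}.
\end{enumerate}
Put $\pi_G=\Ind_B^G\delta$. It is irreducible, already over $\Gsc$, because $\delta\circ\check\alpha\neq1$ for all simple roots $\alpha$ \cite{Abe}.

\begin{prop}\label{propPS}
One has $\Phi(\pi_G)\cong\pi_{G'}$.
\end{prop}

\begin{proof}
Since $k$ is compact, Brown representability gives an object $\Sigma\in D(G)$ representing $V\mapsto\Hom_{D(G)}(k,V)^\ast$. Clearly $\Phi(\Sigma)\cong\Sigma'$. We compute its cohomology.

The representation $C_c^\infty(G,k)$ is acyclic for compact open subgroups. So the building identifies $R\Gamma(G,C_c^\infty(G,k))$ with the complex of compactly supported cochains of $\BB$, that is, with $\St[-r]$. Taking derived invariants under right translation by $K$ gives $H^i(G,\XX_K)=H^{i-r}(K,\St)$. Here the projections $\XX_{K_1}\to\XX_K$ induce the corestrictions. By \eqref{eqPD} we obtain $G$-equivariant isomorphisms
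\[
H^{-i}(\Sigma)=\varinjlim_K\Hom(\XX_K[i],\Sigma)=\varinjlim_KH^{i-r}(K,\St)^\ast=\SD^{d+r-i}(\St).
\]

Let $\nu=\dim G/B$. In the resolution (D3), a parabolic $P$ of semisimple rank $a$ contributes to $\SD(\St)$ in degree $\dim G/P+a\leq\nu$. Hence $\SD^j(\St)=0$ for $j>\nu$, and $\SD^\nu(\St)$ surjects onto $\pi_G$ with kernel of Gelfand--Kirillov dimension less than $\nu$. If $\tau$ is admissible of dimension less than $\nu$, then (D1) gives
\[
\Hom(\SD^\nu(\St),\tau)=\Hom(\SD(\St),\tau[-\nu])=\Hom(\SD(\tau)[\nu],\St).
\]
This vanishes, because $\SD(\tau)[\nu]$ lies in negative degrees. So $\pi_G$ is the only irreducible quotient of the highest nonzero cohomology of $\Sigma$. This description is preserved by $\Phi$.
\end{proof}

The next lemma is a case of the computations of Hauseux \cite{Hau}. We give a proof in our setting.

\begin{lmm}\label{lmmExt}
Induction gives an isomorphism $\Ext^1_T(\delta,\delta)\to\Ext^1_G(\pi_G,\pi_G)$.
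\end{lmm}

\begin{proof}
Lemma \ref{lmmOrbits} in degree $0$, applied to $N$ and the Bruhat cells, shows that the $N$-coinvariants of $\Ind_B^G\sigma$ are $\sigma$. So the map is injective. Its source is the finite-dimensional space $H^1(T,k)=H^1(B,k)$. By (D1) and (D2) its target is isomorphic to
\[
\Ext^1_G(\Ind_B^Gk,\Ind_B^Gk)=\Ext^1_B(C^\infty(B\backslash G,k),k).
\]
It therefore suffices to show that $\Ext^1_B(V,k)=0$ when $V=C_c^\infty(Y,k)$ and $Y$ is a Bruhat cell of positive dimension. If $\dim Y\geq2$, this is Lemma \ref{lmmOrbits}.

If $\dim Y=1$, then $Y=N/N_1\cong\Qp$, and $T$ acts on it through a simple root $\alpha$. The group $N_1$ is divisible, so it acts trivially on every extension of $V$ by $k$. Since $\Hom_{\Qp}(V,k)=0$, the group $\Ext^1_B(V,k)$ embeds into the $T$-invariants of
\[
\Ext^1_{\Qp}(V,k)=\Ext^1_{\Zp}(C^\infty(\Zp,k),k)\cong H^1(\Zp,k).
\]
For $u\in\Zp^\times$, the element $\check\alpha(u)$ acts on this line by $u^{\pm2}$. As $p\geq5$, there are no nonzero invariants.
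\end{proof}

\section{Every equivalence lifts to characteristic zero}\label{secLift}

\subsection{The obstruction group}

Let $\CC=C_c^\infty(G,k)$. The first factor of $G\times G$ acts by right translation and the second by left translation.

\begin{prop}\label{propHH}
One has $\Ext^2_{G\times G}(\CC,\CC)=0$.
\end{prop}

\begin{proof}
For an open subgroup $U\subset G$, tensoring with $\CC$ gives maps
\[
\theta^i_U\colon H^i(U,k)\to\Ext^i_{U\times G}(\CC,\CC).
\]
We claim that, for $U$ uniform, $\theta^i_U$ is bijective for $i\leq2$ and injective for $i=3$. Grant this. All stabilizers in the resolution \eqref{eqBar} for $U\subset G$ are uniform, so comparing spectral sequences shows that $\theta^2_G$ is bijective. Now $H^2(G,k)$ embeds into $H^2(\Gsc,k)$, which is continuous cohomology \cite{Fus}. By Moore's theorem \cite{Moo}, the topological fundamental group of $\Gsc$ is a quotient of $\mu(\F)$. As $\mu_p\not\subset\F$, we get $H^2(G,k)=0$.

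It remains to prove the claim. Write $U=\exp(\mathfrak u)$ and $U_n=\exp(p^n\mathfrak u)$. As a representation of $U\times G$, the space $\CC$ is the union of the permutation representations $k[G/U_n]$. The stabilizer of the base point is
$\Delta_n=\{(u,v)\in U\times U: v\in uU_n\}$.
Since $\CC$ is acyclic for $1\times U_n$, we have
\[
H^i(\Delta_n,\CC)=A_n^i,\qquad\text{where }A_n^i=H^i(U,k[U_n\backslash G])
\]
and $U$ acts by conjugation. The transition maps are induced by the projections $U_{n+1}\backslash G\to U_n\backslash G$. So there are exact sequences
\[
0\to{\varprojlim}^1A_n^{i-1}\to\Ext^i_{U\times G}(\CC,\CC)\to\varprojlim A^i_n\to0.
\]
The composite of $\theta^i_U$ with the last map is induced by the trivial coset. We decompose $A_n^i=\bigoplus_YA^i_n(Y)$ according to the double cosets $Y=UgU$. Each summand is finite-dimensional. Two things have to be checked.

\emph{The map $H^i(U,k)\to\varprojlim A^i_n$ is bijective for $i\leq3$.} We have
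\[
\varprojlim A_n^i(Y)=\Ext^i_U(C^\infty(Y,k),k).
\]
A non-trivial conjugacy class of $\GG^{\mathrm{ad}}$ has $\F$-dimension at least $2$, and at least $4$ if $r\geq2$. As $d+r>4$, all orbits of $U$ on $G\smallsetminus\{1\}$ thus have dimension at least $4$. By Lemma \ref{lmmOrbits}, for $i\leq3$ the limit above is zero if $Y\neq U$, and is $H^i(U,k)$ if $Y=U$. Finally, $\varprojlim A_n^i$ embeds into $\prod_Y\varprojlim A_n^i(Y)$.

\emph{One has $\varprojlim^1A^i_n=0$ for $i\leq1$.} It suffices to show that, for all but finitely many $Y$, all the transition maps of $(A_n^i(Y))_n$ vanish. The stabilizer of $U_ng$ in $U$ is $S_n=\exp(\mathfrak s_n)$, where
\[
\mathfrak s_n=\{y\in\mathfrak u:\Ad(g)y-y\in p^n\mathfrak u\}.
\]
From $[\mathfrak u,\mathfrak u]\subset p\mathfrak u$ we get $[\mathfrak s_n,\mathfrak s_n]\subset p\mathfrak s_n$, so $S_n$ is uniform. By Shapiro's lemma the transition maps are sums of corestrictions $H^i(S_{n+1},k)\to H^i(S_n,k)$.

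The quotient $\mathfrak s_n/\mathfrak s_{n+1}$ is killed by $p$. Its dimension is the number of elementary divisors of $\Ad(g)-1$ of valuation at most $n$. This is at least the minimal number of generators of $(\Ad(g)\mathfrak u+\mathfrak u)/\mathfrak u$. By the Cartan decomposition, for $g$ outside a compact set the latter is at least the dimension of the unipotent radical of some proper parabolic subgroup, hence at least $2$. For such $g$, restriction from $S_n$ to $S_{n+1}$ has rank at most $d-2$ on $H^1$. By Lazard's theorem it vanishes on $H^{d-1}$ and $H^d$. Dually, corestriction vanishes on $H^1$ and $H^0$.
\end{proof}

\subsection{The lifted functor}

\begin{prop}\label{propLift}
The functor $\Phi$ extends to an exact $\Lambda$-linear functor $\tPhi$ on smooth $\Lambda[G]$-modules killed by a power of $p$. It induces a fully faithful functor from $\OO$-lattices of $G$ to $\OO$-lattices of $G'$, compatible with extension of scalars and with reduction modulo powers of $\varpi$.
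\end{prop}

\begin{proof}
A smooth representation of $G\times G$ is an object of $\Rep(G)$ with an action of $G$ for which it is the union of its invariants under open subgroups. So $\Phi$ induces an equivalence $\Rep(G\times G)\to\Rep(G\times G')$. Let $M$ be the image of $\CC$. By Proposition \ref{propHH}, $\Ext^2(M,M)=0$. This group contains the obstruction to lifting a flat deformation of $M$ from $\Lambda_n$ to $\Lambda_{n+1}$ (see \cite{Low}). Hence there are smooth representations $M_n$ of $G\times G'$, flat over $\Lambda_n$, with $M_1=M$ and $M_{n+1}/p^n=M_n$.

Let $V$ be a smooth $\Lambda_n[G]$-module. The modules $(M_n\otimes_{\Lambda_n}V)^{G_F}$, together with the trace maps, form a $G$-equivariant coefficient system on $\BB$. Let $\mathcal K_\bullet(V)$ be the $G$-coinvariants of its chain complex. This is a complex of smooth representations of $G'$, independent of $n$.

If $pV=0$, then $(M\otimes V)^{G_F}=\Phi(\cind_{G_F}^GV)$, so $\mathcal K_\bullet(V)=\Phi(\Ch_\bullet(\BB,k)\otimes V)$ is a resolution of $\Phi(V)$. The first formula holds for all $V\in\Rep(G_F)$, and its right side is exact in $V$. Hence $M$, and with it every $M\otimes_kV$, is injective over $G_F$. By d\'evissage, $M_n\otimes V$ is $G_F$-acyclic for every $\Lambda_n[G]$-module $V$. As $\operatorname{Stab}(F)/G_F$ has order prime to $p$, each $\mathcal K_a$ is an exact functor. By d\'evissage again, $\mathcal K_\bullet(V)$ has homology only in degree $0$. So $\tPhi=H_0\mathcal K_\bullet$ is exact and extends $\Phi$.

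For a lattice $V$ put $\tPhi(V)=\varprojlim\tPhi(V/p^n)$. By exactness this is a lattice with the expected reductions. For full faithfulness it suffices to show that
\[
\Hom(V,A)\to\Hom(\tPhi V,\tPhi A)
\]
is bijective when $V$ and $A$ are smooth $\Lambda_n[G]$-modules and $V$ is flat. If $pA=0$, then $\Ext^i_{\Lambda_n[G]}(V,A)=\Ext^i_{k[G]}(V/p,A)$, so $\tPhi$ is bijective on both $\Hom$ and $\Ext^1$. The general case follows from the five lemma. Finally, an $\OO$-lattice is a $\Lambda$-lattice with an action of $\OO$.
\end{proof}

Let $T_p\cong T^1\times\Zp^r$ be the pro-$p$ completion of $T$. It is torsion-free, so $R=\Lambda[[T_p]]$ is a power series ring. The $\OO$-points of $R$ are the continuous characters $\psi\colon T_p\to1+\varpi\OO$. For such a character, let
\[
\Pi_\psi=\Ind_B^G([\delta]\psi)
\]
be the continuous induction over $\OO$, where $[\delta]$ is the Teichm\"uller lift of $\delta$. We call the lattices $\Pi_\psi$ and the trivial lattice $\OO$ \emph{standard}.

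\begin{lmm}\label{lmmDef}
One has $\tPhi(\OO)\cong\OO$. Moreover, there is an isomorphism of $\Lambda$-algebras $\varphi^\ast\colon R'\to R$ such that $\tPhi(\Pi_\psi)\cong\Pi'_{\varphi(\psi)}$ for all $\OO$ and $\psi$, where $\varphi(\psi)=\psi\circ\varphi^\ast$.
\end{lmm}

\begin{proof}
The lattice $\tPhi(\OO)$ is a character with trivial reduction, and $G'$ has no non-trivial abelian pro-$p$ quotient. This proves the first claim.

For the second, we first check that $R$ pro-represents the flat deformations of $\pi_G$ over artinian local $\Lambda$-algebras $A$ with residue field $k$ (compare \cite{HSS}). By d\'evissage the $N$-coinvariants of $\Ind_B^G\chi$ are $\chi$ for every character $\chi\colon T\to A^\times$. So $\Ind_B^G\chi$ determines $\chi$ and has only scalar endomorphisms. Suppose that a deformation over $A$ is induced modulo an ideal of length one. The inducing character lifts to $A$. The given deformation differs from the induction of this lift by an element of $\Ext^1_G(\pi_G,\pi_G)$, and by Lemma \ref{lmmExt} we can remove this element by changing the lift. So all deformations are induced.

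Being exact, $\tPhi$ preserves flatness over $A$ and commutes with base change. By Proposition \ref{propPS} it gives a morphism of deformation functors, hence a local homomorphism $R'\to R$. This is bijective on tangent spaces because $\Phi$ is an equivalence. Both rings are power series rings, so it is an isomorphism. The isomorphisms modulo $\varpi^n$ can be chosen compatibly, since all automorphisms are scalar.
\end{proof}

\section{The centre of the enveloping algebra acts on deformations of compact objects}\label{secCasimir}

This section concerns a single group $G$. Let $\Zg(\g)$ be the centre of the enveloping algebra of the $\Qp$-Lie algebra $\g$. If $\Pi$ is a standard lattice, then $\Zg(\g)$ acts on the locally analytic vectors of $\Pi[1/p]$ through a character $\zeta_\Pi$.

We will approximate an arbitrary lattice by a complex of analytic vectors on the building. The error will be killed by $\varpi^c$, where $c$ does not depend on $L$. For $L$ very ramified, this is small compared with $p$. We assume from now on that $e_L\geq2$.

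\subsection{Analytic vectors}

Let $K=\exp(\kk)$ be uniform, with ordered basis $g_1,\dots,g_m$. Put $x_i=(g_i-1)/\varpi$ and $x^\alpha=x_1^{\alpha_1}\cdots x_m^{\alpha_m}$, and define
\begin{align*}
\DD(K)&=\Big\{\sum c_\alpha x^\alpha: c_\alpha\in\OO,\ c_\alpha\to0\Big\},\\
\DD(K)_j&=\Big\{\sum c_\alpha x^\alpha\in\DD(K): v_\varpi(c_\alpha)+|\alpha|\geq j\text{ for all }\alpha\Big\}.
\end{align*}
The norms $\|\cdot\|_s$ of \cite[\S4]{ST} are submultiplicative and independent of the basis for $1/p\leq s<1$. Taking $s=|\varpi|$ and $s=|\varpi|^2$, we see that $\DD(K)$ is a ring filtered by the ideals $\DD(K)_j$, independently of the basis and functorially in $K$. Commutators in $K$ are $p$-th powers, so
\[
\DD(K)/\varpi=\Sym(k\otimes\kk),
\]
where $y\in\kk$ corresponds to $(\exp(y)-1)/\varpi$. The logarithm series embeds $\kk$ into $\DD(K)[1/p]$ as a Lie algebra.

Let $\An(K)$ be the module of linear forms $\phi\colon\DD(K)\to\OO$ with $\phi(x^\alpha)\to0$. We let $K$ act by $(g\phi)(\mu)=\phi(g^{-1}\mu)$. Then $\An(K)/\varpi$ is the graded dual of $\Sym(k\otimes\kk)$. For a lattice $V$ we put
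\[
V_K=(\An(K)\hot V)^K.
\]
Evaluation at $1$ identifies $V_K$ with the set of $v\in V$ such that the $x^\alpha v$ lie in $V$ and tend to $0$. It is a $p$-adically complete $\DD(K)$-module, and its elements are locally analytic by Amice's theorem.

We call a lattice $V$ of a compact group $S$ \emph{almost acyclic} if
\[
\varpi H^0(S,V^\dagger)=(V^S)^\dagger\qquad\text{and}\qquad\varpi H^i(S,V^\dagger)=0\quad\text{for }i>0.
\]
This property passes to direct summands and is preserved by induction from open subgroups.

\begin{lmm}\label{lmmKoszul}
Let $S=\exp(\mathfrak s)$ be uniform of dimension $m$.
\begin{enumerate}[label=(\roman*)]
\item There is an exact sequence of lattices $0\to\OO\to A^0\to\cdots\to A^m\to0$ in which each $A^i$ is a finite direct sum of copies of $\An(S)$.
\item Let $K_1,\dots,K_s\supset S$ be uniform groups such that $\mathfrak s/p\to\bigoplus_i\kk_i/p$ is injective. Let $M$ be a lattice on which $S$ acts by a character congruent to $1$ modulo $\varpi^2$. Then $V=\An(K_1)\hot\cdots\hot\An(K_s)\hot M$ is almost acyclic for $S$.
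\end{enumerate}
\end{lmm}

\begin{proof}
Filter $\OO[[S]]$ by the powers of its maximal ideal $\mathfrak m$. The graded ring is $k[\varpi]\otimes\Sym(k\otimes\mathfrak s)$. The Koszul resolution of $k[\varpi]$ lifts to a resolution $(P_\bullet,\partial)$ of $\OO$ by finite free $\OO[[S]]$-modules \cite[V.2.1]{Laz}. The entries of $\partial$ lie in $\mathfrak m$, and $\mathfrak m^j\subset\varpi^j\DD(S)$. Therefore
\[
P'_\bullet=(\DD(S)\otimes P_\bullet,\ \varpi^{-1}\partial)
\]
is a complex of $\DD(S)$-modules whose reduction is the Koszul complex of $\Sym(k\otimes\mathfrak s)$. Dualizing $P'_\bullet\to\OO$ gives a sequence as in (i). It is exact modulo $\varpi$, hence exact.

In (ii), the group $S$ acts trivially on $V/\varpi$, so $V$ is a $\DD(S)$-module. We have
\[
V/\varpi=M/\varpi\otimes\Big(\text{graded dual of }\Sym\big(\textstyle\bigoplus_ik\otimes\kk_i\big)\Big).
\]
Up to sign, $\mathfrak s$ acts on it through its diagonal embedding. By the injectivity assumption this symmetric algebra is free over $\Sym(k\otimes\mathfrak s)$. So the complex $(A^\bullet,\partial')=\Hom(P'_\bullet,V)$ is exact in positive degrees modulo $\varpi$, and is therefore a resolution of $V^S$. Consequently $(A^{\bullet\dagger},\partial')$ is a resolution of $(V^S)^\dagger$ by divisible modules. The groups $H^i(S,V^\dagger)$ are computed by $(A^{\bullet\dagger},\varpi\partial')$, and (ii) follows.
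\end{proof}

\subsection{A uniform estimate on the building}

For a facet $F$, let $\g_F^+$ be the Lie lattice of the pro-$p$ radical of its parahoric subgroup. In any apartment containing $F$, it is the sum of a toral part that does not depend on $F$ and of the root lattices of the affine roots that are positive on $F$. Fix $m_0$ so large that each $K_F=\exp(\kk_F)$, with $\kk_F=p^{m_0}\g_F^+$, is a uniform subgroup of $G_F$. Then $gK_Fg^{-1}=K_{gF}$, and $K_F\subset K_{F_1}$ when $F$ is a face of $F_1$. We put $K=K_C$ and abbreviate $V_F=V_{K_F}$.

For a lattice $J$, the inclusions $J_{F_1}\subset J_F\subset J$ define an augmented complex
\[
QJ=\Ch_\bullet\big(\BB,(J_F^\dagger)_F\big)\longrightarrow J^\dagger
\]
in $\TT_\OO$. By the analogue of \eqref{eqBuilding}, the category $\TT_\OO$ has global dimension at most $d+r+1$, and its injective objects are divisible. Given a lattice $\Pi$, choose an injective resolution $\Pi^\dagger\to J^{\bullet\dagger}$ of at most that length. Let $\mathbf Q\Pi$ be the total complex of $QJ^\bullet$. We obtain a functorial morphism $\mathbf Q\Pi\to\Pi^\dagger$ in $D(\TT_\OO)$, whose cone we call $\mathbf R\Pi$.

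\begin{prop}\label{propEstimate}
There is a constant $c$, independent of $L$ and of $\Pi$, such that $\varpi^c$ kills $H^\ast(K,\mathbf R\Pi)$.
\end{prop}

\begin{proof}
By Lemma \ref{lmmKoszul}(i) and the bound on the length of the resolution, it suffices to prove the following. If $J^\dagger$ is injective, then $\varpi^{r+1}$ kills the cohomology of the cone of
\begin{equation}\label{eqAug}
R\Gamma(K,\An(K)\otimes QJ)\to R\Gamma(K,\An(K)\otimes J^\dagger)=J_C^\dagger.
\end{equation}
Put $N_F=\An(K)\hot J_F$. Let $S_F=K\cap G_F$, which is the stabilizer of $F$ in $K$.

\emph{Step 1: $N_F$ is almost acyclic for $S_F$.} As a representation of $G_F$, the lattice $J$ is a direct summand of the module of continuous functions $G_F\to M$, for some complete torsion-free module $M$. So $J_F$ is a direct summand of $\Ind_{K_F}^{G_F}(\An(K_F)\hot M)$. By Mackey's formula it suffices to show that $\An(K)\hot\An(K_F)\hot M$ is almost acyclic for $K\cap K_F$. This is Lemma \ref{lmmKoszul}(ii), because $p\kk_C\cap p\kk_F=p(\kk_C\cap\kk_F)$.

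Let $\mathcal M_\bullet=\Ch_\bullet(\BB,(N_F)_F)^K$. Cohomology of $K$ commutes with direct sums. So Step 1 shows that $\varpi^{r+1}$ kills the cohomology of the cone of
\[
\mathcal M_\bullet^\dagger\to R\Gamma(K,\An(K)\otimes QJ).
\]
It remains to show that the composite with \eqref{eqAug} is a quasi-isomorphism. For this it suffices that $\mathcal M_\bullet$ be a resolution of $J_C$.

\emph{Step 2: let $F$ be a facet, and let $C_1$ be the chamber closest to $C$ among those having $F$ as a face. Then $S_{C_1}=S_F$ and $N_{C_1}^{S_F}=N_F^{S_F}$.} The first equality holds because $K$ fixes $C$. Choose an apartment containing $C$ and $C_1$. An affine root that is positive on $C_1$ and zero on $F$ is positive on $C$. Therefore
\[
\kk_{C_1}=\kk_F+(\kk_{C_1}\cap\kk_C).
\]
So $K_{C_1}$ has an ordered basis whose first members lie in $K_F$ and whose remaining members lie in $K_{C_1}\cap K\subset S_F$. The corresponding monomials of $\DD(K_{C_1})$ factor as $y^\alpha=y^{\alpha_1}y^{\alpha_2}$, with $y^{\alpha_1}\in\DD(K_F)_{|\alpha_1|}$ and $y^{\alpha_2}\in\DD(K)_{|\alpha_2|}$.

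An element of $N_F^{S_F}$ is an $S_F$-equivariant map $\phi\colon\DD(K)\to J_F$ with $\phi(x^\beta)\to0$. Given $n$, there is then a $j$ such that $\lambda\phi(\mu)\in\varpi^nJ$ for $\lambda\in\DD(K_F)$ and $\mu\in\DD(K)$, as soon as one of $\lambda,\mu$ lies in the $j$-th step of the filtration. Now
\[
y^\alpha\phi(x^\beta)=y^{\alpha_1}\phi(y^{\alpha_2}x^\beta).
\]
These elements lie in $J$ and tend to $0$ as $|\alpha|+|\beta|\to\infty$. This means that $\phi\in N_{C_1}$.

\emph{Step 3: the contraction.} Filter $\mathcal M_\bullet$ by the gallery distance from $C$ to the chamber $C_1$ attached to $F$ in Step 2. If $F$ is a face of $C$, then $N_F^K=J_C$, because $K_F\subset K$. So the first step of the filtration is the chain complex of a simplex with constant coefficients $J_C$.

For $C_1\neq C$, the facets attached to $C_1$ are the faces of $C_1$ that contain a certain non-empty face. This face is proper, because the affine Weyl group has no longest element. By Step 2 the coefficients are constant on this interval of faces, so they form an acyclic complex. The higher graded pieces of $\mathcal M_\bullet$ are direct sums of such complexes, indexed by $K$-orbits of chambers. Hence $\mathcal M_\bullet$ is a resolution of $J_C$.
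\end{proof}

\subsection{Construction of the action}

\begin{thm}\label{thmCasimir}
Let $V$ be a $\Lambda$-lattice such that $V/pV$ is a direct sum of copies of a representation that is compact in $D(G)$. Assume that $e_L$ is large enough, depending on $V/pV$, and put $V_\OO=V\otimes_\Lambda\OO$. Then for each $z\in\Zg(\g)$ there is a central element $z_V$ of $\End_{\OO[G]}(V_\OO)[1/p]$ with the following property. If $\Pi=\OO$, or if $\Pi=\Pi_\psi$ with $\psi\equiv1\bmod\varpi^2$, then for some $s\geq1$
\[
\phi\circ(z_V-\zeta_\Pi(z))^s=0\qquad\text{for all }\phi\in\Hom_{\OO[G]}(V_\OO,\Pi).
\]
\end{thm}

\begin{proof}
Call $Y\in D(G)$ \emph{controlled} if there is a constant $c(Y)$ such that $\varpi^{c(Y)}$ kills
\[
\Hom_{D(\TT_\OO)}(Y\otimes_k\OO/p,\ \mathbf R\Pi[i])
\]
for all $L$, all $\OO$-lattices $\Pi$ and all $i$. Controlled objects form a thick subcategory. It contains $\XX_K$ by Proposition \ref{propEstimate}, since $R\Hom(\XX_K\otimes_k\OO/p,-)$ is the fibre of multiplication by $p$ on $R\Gamma(K,-)$. So it contains all compact objects. A direct sum of copies of a controlled object is controlled with the same constant. Thus $V/pV$ is controlled, say with constant $c$. We take $e_L>c$.

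Let $A=\Hom(V_\OO^\dagger,\mathbf R\Pi[i])$. The sequence
\[
0\to V_\OO/p\to V_\OO^\dagger\xrightarrow{p}V_\OO^\dagger\to0
\]
shows that $A/pA$ embeds into $\Hom(V_\OO/p,\mathbf R\Pi[i])$. Hence $\varpi^cA\subset pA\subset\varpi^{c+1}A$, so $\varpi^cA$ is divisible. On the other hand, $R\Hom(V_\OO^\dagger,-)=R\varprojlim R\Hom(V_\OO/p^n,-)$, so $A$ is derived $p$-complete. In particular $\Hom_\OO(L,A)=0$, and therefore $\varpi^cA=0$. We conclude that, for every lattice $\Pi$,
\begin{equation}\label{eqIso}
\Hom_{D(\TT_\OO)}(V_\OO^\dagger,\mathbf Q\Pi)[1/p]\xrightarrow{\ \cong\ }\Hom_{\OO[G]}(V_\OO,\Pi)[1/p].
\end{equation}

The element $z$ is $\Ad(G)$-invariant, and there are finitely many orbits of facets. After multiplying $z$ by a power of $p$, we may thus assume that $z\in\DD(K_F)$ for all $F$. It then acts on the coefficient systems $(J_F)_F$, commuting with $G$ and functorially in $J$. So it acts on $\mathbf Q\Pi$. Through \eqref{eqIso} it acts on $\Hom(V_\OO,\Pi)[1/p]$, commuting with composition on both sides. Put $z_V=z\cdot\mathrm{id}_{V_\OO}$. Then $z\cdot\phi=\phi\circ z_V$ for every $\phi$, and $z_V$ is central.

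Finally, let $\Pi$ be as in the statement. By \eqref{eqIso} it suffices to show that a nonzero multiple of $z-\zeta_\Pi(z)$ is nilpotent on $\mathbf Q\Pi$. All complexes involved are bounded. So it is enough that such a multiple kill the cohomology of each $J_F^{\bullet\dagger}$, which is $H^\ast(K_F,\An(K_F)\otimes\Pi^\dagger)$.

The restriction of $\Pi$ to $K_F$ is a finite direct sum of representations $\Ind_S^{K_F}\chi$. Here $\chi\equiv1\bmod\varpi^2$, and $S$ is either $K_F$ or its intersection with a Borel subgroup. In both cases $S$ is uniform and its Lie lattice is saturated in $\kk_F$. By Shapiro's lemma and Lemma \ref{lmmKoszul}(ii), the lattice $\An(K_F)\hot\Pi$ is almost acyclic for $K_F$. So $\varpi$ kills the higher cohomology and maps $H^0$ into $\Pi_F^\dagger$. On the latter module $z$ acts by $\zeta_\Pi(z)$, because $\Pi_F$ consists of locally analytic vectors.
\end{proof}

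\section{The lifted functor respects infinitesimal characters}\label{secInf}

By Lemma \ref{lmmDef}, the functor $\tPhi$ takes standard lattices to standard lattices.

\begin{prop}\label{propInf}
Let $\Pi_1$ and $\Pi_2$ be standard lattices with $\zeta_{\Pi_1}=\zeta_{\Pi_2}$. Then $\zeta_{\tPhi\Pi_1}=\zeta_{\tPhi\Pi_2}$.
\end{prop}

\begin{proof}
Write $\zeta$ for the common infinitesimal character, and fix $z'\in\Zg(\g')$. We transport $z'$ to a distribution on $G$, and then show that this distribution is a series of elements of $\Zg(\g)$.

\emph{Step 1: a test object.} Fix a Lie lattice $\g_0\subset\g$, and put $K_n=\exp(p^n\g_0)$ for large $n$. Let $\mathscr U_n$ be the $p$-adic completion of the enveloping algebra of $\Lambda\otimes_{\Zp}p^{n-1}\g_0$. The exponential series gives a homomorphism $K_n\to1+p\mathscr U_n$. Let $V_n$ be the $p$-adic completion of $\cind_{K_n}^G\mathscr U_n$. Then $V_n/p$ is a direct sum of copies of $\XX_{K_n}$. Right multiplication by $K_n$ commutes with the action of $G$ on $V_n$.

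Choose nonzero locally analytic vectors $v_i\in\Pi_i$. Choose $m$ so that both maps $y\mapsto\exp(y)v_i$ are given by power series converging on the rigid ball $p^m\g_0$. The algebra $\mathscr U_n$ acts on the Banach space of such vectors for $n>m$, compatibly with $K_n$. Fix $n>m$ so large that
\begin{equation}\label{eqNearOne}
g\in G,\quad(\Ad(g^{-1})-1)\g_0\subset p^{n-1}\g_0\qquad\Longrightarrow\qquad g\in K_m.
\end{equation}

The lattice $\tPhi(V_n)$ satisfies the hypothesis of Theorem \ref{thmCasimir} for $G'$. We enlarge $L$ so that the theorem applies to it and to both lattices $\tPhi\Pi_i$. By full faithfulness, $z'_{\tPhi V_n}=\tPhi(\xi)$ for a central element $\xi$ of $\End(V_{n,\OO})[1/p]$. Let $\phi_i\in\Hom(V_{n,\OO},\Pi_i)[1/p]$ be the map $g\otimes u\mapsto guv_i$. Then, for some $s$,
\begin{equation}\label{eqEigen}
\phi_i\circ\big(\xi-\zeta_{\tPhi\Pi_i}(z')\big)^s=0.
\end{equation}

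\emph{Step 2: $\xi$ is supported near the identity.} Write
\[
\mu=\xi(1\otimes1)=\sum_{g\in G/K_n}g\otimes\mu_g,\qquad\mu_g\in\mathscr U_n\otimes_\Lambda L.
\]
Since $\xi$ is central, $h\mu=\mu h$ for all $h\in K_n$. For $h$ close to $1$ this gives $(g^{-1}hg)\mu_g=\mu_gh$. Differentiating, we get
\[
(\Ad(g^{-1})y-y)\,\mu_g=[\mu_g,y]\qquad\text{for all }y\in\g.
\]
The norm of $\mathscr U_n\otimes L$ is multiplicative, because $\mathscr U_n/p$ is a polynomial ring. Moreover, $\|[\mu_g,y]\|\leq|p|^{n-1}\|\mu_g\|\,\|y\|$. So if $\mu_g\neq0$, then $g\in K_m$ by \eqref{eqNearOne}. In particular, the sum defining $\mu$ is finite.

\emph{Step 3: $\xi$ acts through the infinitesimal character.} By Step 2, $\mu$ acts by right translation on the rigid analytic functions on $K_m$. The linear form $\ell(f)=(\mu f)(1)$ is continuous and invariant under conjugation by $K_n$. Apply it to the polynomial function $\exp(y)\mapsto y^j/j!$, which takes values in a finite-dimensional subspace of the enveloping algebra. The result $z_j$ is invariant under $\Ad(K_n)$, so it lies in $\Zg(\g)\otimes L$. The orbit map of $v_i$ is the convergent sum $\sum_jy^jv_i/j!$. Applying $\ell$ to it gives
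\[
\mu v_i=\sum_jz_jv_i=a\,v_i,\qquad\text{where }a=\sum_j\zeta(z_j)
\]
does not depend on $i$. Thus $\phi_i\circ\xi=a\phi_i$. By \eqref{eqEigen}, $\zeta_{\tPhi\Pi_i}(z')=a$ for $i=1,2$.
\end{proof}

\section{The field and the root system are determined}\label{secMain}

\subsection{The induced map on weights is linear}\label{subsecLinear}

Let $\mathfrak t$ be the Lie algebra of $T$ and $\mathfrak t^\ast$ its $\Qp$-linear dual. Then
\[
\mathfrak t^\ast_{\overline L}=\bigoplus_{\F\hookrightarrow\overline L}X\otimes\overline L,
\]
where $X$ is the root lattice and the embeddings are $\Qp$-linear. The Weyl group of $\g\otimes_{\Qp}\overline L$ is $\WW=\prod_{\F\hookrightarrow\overline L}W_0$. Let $\rho\in\mathfrak t^\ast_{\overline L}$ be the half-sum of the roots of $B$. Every character $\psi$ has a differential $\mathrm d\psi\in\mathfrak t^\ast_{\overline L}$, and every element of $\mathfrak t^\ast_{\overline L}$ arises in this way. By Harish-Chandra's theorem,
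\begin{equation}\label{eqHC}
\zeta_{\Pi_{\psi_1}}=\zeta_{\Pi_{\psi_2}}\iff\mathrm d\psi_1-\rho\in\WW(\mathrm d\psi_2-\rho).
\end{equation}
The trivial lattice has the same infinitesimal character as $\Pi_\psi$ for $\psi=1$.

\begin{lmm}\label{lmmLog}
Let $u\in R$ be congruent to $1$ modulo the maximal ideal. Assume that $\log u(\psi)$ takes only finitely many values as $\psi$ runs over the characters of finite order. Then $u\in(1+p\Lambda)\cdot T_p$.
\end{lmm}

\begin{proof}
We may assume that $u$ takes the value $1$ at the trivial character. Let $\sigma$ be the Frobenius of $\Lambda$, extended to $\Lambda[\mu_{p^\infty}]$ so as to fix the $p$-power roots of unity. Let $\mathrm{Fr}$ be the $\sigma$-semilinear endomorphism of $R$ with $\mathrm{Fr}(t)=t^p$ for $t\in T_p$. Since $\mathrm{Fr}(u)\equiv u^p\bmod p$, the element
\[
w=p^{-1}\log\big(u^p/\mathrm{Fr}(u)\big)
\]
lies in $R$. For $\psi$ of finite order, $w(\psi)=\log u(\psi)-p^{-1}\sigma(\log u(\psi^p))$, so $w$ takes finitely many values on these characters. They are Zariski dense in the spectrum of the domain $R\otimes_\Lambda\OO$, for every $\OO$. Hence $w$ is constant, and so $w=0$. This gives $\mathrm{Fr}(u)=u^p$.

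Let $t_1,\dots,t_m$ be a basis of $T_p$, and expand $\log u$ as a formal power series in the $\log t_i$. A coefficient $a$ of degree $j$ satisfies $p^j\sigma(a)=pa$. It follows that $\log u=\sum_ia_i\log t_i$ with $\sigma(a_i)=a_i$. The $a_i$ are the linear coefficients of $u$, so they lie in $\Lambda^{\sigma=1}=\Zp$. Therefore $u=\prod_it_i^{a_i}$.
\end{proof}

\begin{prop}\label{propLinear}
There is a $\Qp$-linear isomorphism $A\colon\mathfrak t^\ast\to\mathfrak t'^\ast$ such that $A\WW A^{-1}=\WW'$ and $A\rho\in\WW'\rho'$.
\end{prop}

\begin{proof}
By Proposition \ref{propInf} and \eqref{eqHC}, the weight $\mathrm d\varphi(\psi)$ takes finitely many values as $\psi$ runs over the characters with $\mathrm d\psi=0$. For $t'\in T'^1$ we have
\[
\log\varphi^\ast(t')(\psi)=\mathrm d\varphi(\psi)(\log t').
\]
So Lemma \ref{lmmLog} gives $\varphi^\ast(t')=c(t')\,a(t')$, for homomorphisms $c\colon T'^1\to1+p\Lambda$ and $a\colon T'^1\to T_p$. The function $\psi\mapsto\log\psi(a(t'))$ takes finitely many values on the characters of $T_p/T^1\cong\Zp^r$. Hence $a(t')\in T^1$.

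The map $a$ is injective because $\varphi^\ast$ is. Thus $\dim\mathfrak t'\leq\dim\mathfrak t$, and equality holds because the argument also applies to $\Phi^{-1}$. So the transpose $A$ of the differential of $a$ is an isomorphism, and $\mathrm d\varphi(\psi)=A\,\mathrm d\psi+\mathrm dc$.

Consider the affine map $f(\lambda)=A(\lambda+\rho)+\mathrm dc-\rho'$. By Proposition \ref{propInf} and \eqref{eqHC}, we have $f(w\lambda)\in\WW'f(\lambda)$ for all $w\in\WW$ and all $\lambda\in\mathfrak t^\ast_{\overline L}$. An affine space over $\overline L$ is not a finite union of proper affine subspaces, so $f\WW f^{-1}\subset\WW'$. Using $\Phi^{-1}$ again, we see that the two groups have the same order, so this inclusion is an equality. Each group has $0$ as its only fixed point. Hence $f(0)=0$, that is, $f=A$.

Finally, apply Proposition \ref{propInf} to the trivial lattice and to $\Pi_\psi$ with $\psi=1$. Since $\tPhi(\OO)\cong\OO$, we get $f(-\rho)\in\WW'(-\rho')$.
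\end{proof}

\subsection{Main result: reconstruction from the abelian category}

We return to the original groups $G=\GG(\F)$ and $G'=\GG'(\F')$, and to an arbitrary field $k$ of characteristic $p$.

\begin{thm}\label{thmMain}
Assume that $\GG$ and $\GG'$ are split connected reductive groups with irreducible root systems, and that $G$ and $G'$ have no element of order $p$. If $\Rep(G)$ and $\Rep(G')$ are equivalent as $k$-linear categories, then $\F\cong\F'$ over $\Qp$ and the two root systems are isomorphic.
\end{thm}

\begin{proof}
We extend scalars to $\overline k$ and apply Proposition \ref{propReduction}. The case $d+r=4$ was settled after that proposition. Otherwise, let $A$ be as in Proposition \ref{propLinear}.

The summands $X\otimes\overline L$ of $\mathfrak t^\ast_{\overline L}$ are irreducible and pairwise non-isomorphic representations of $\WW$. So the commutant of $\WW$ is $\F\otimes_{\Qp}\overline L$, and its intersection with $\End_{\Qp}(\mathfrak t^\ast)$ is $\F$. Conjugation by $A$ is therefore an isomorphism of $\Qp$-algebras $\F\to\F'$.

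The map $A$ also carries each summand to a summand. So $W_0$ and $W_0'$ are conjugate as reflection groups. By the classification, the root systems are isomorphic unless they are $B_r$ and $C_r$ with $r\geq3$.

In that case $W_0$ is the group of signed permutation matrices. An element of its normalizer in $\GL_r$ preserves each of the two conjugacy classes of reflections, since these have different sizes. Hence it is a scalar multiple of an element of $W_0$. The condition $A\rho\in\WW'\rho'$ would then make $(2r-1,\dots,3,1)$ proportional to a signed permutation of $(r,\dots,2,1)$. Comparing the ratios of the largest to the smallest entry gives $2r-1=r$, which is false.
\end{proof}

\subsection{Consequence: reconstruction from the differential graded algebra}

\begin{cor}\label{corDGA}
Assume that $G$ and $G'$ satisfy the hypotheses on the groups in Theorem \ref{thmMain}. If their pro-$p$ Iwahori--Hecke differential graded algebras are quasi-isomorphic over $k$, then $\F\cong\F'$ over $\Qp$ and the two root systems are isomorphic.
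\end{cor}

\begin{proof}
A chain of quasi-isomorphisms induces a $k$-linear triangulated equivalence of derived categories which preserves the free module of rank one. By \cite{Sch} we obtain an equivalence $D(G)\to D(G')$ that takes $\XX_I$ to $\XX_{I'}$.

An object $V\in D(G)$ lies in degrees $\geq0$ if and only if $\Hom(\XX_I,V[i])=0$ for all $i<0$. Indeed, for every open subgroup $K\subset I$ the representation $\XX_K$ is an iterated extension of copies of $\XX_I$, and $H^i(V)=\varinjlim_K\Hom(\XX_K,V[i])$. So the equivalence preserves the standard $t$-structures. It restricts to an equivalence $\Rep(G)\to\Rep(G')$, and Theorem \ref{thmMain} applies.
\end{proof}

\end{document}
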